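\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{conj}{Conjecture}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\meas}{\operatorname{meas}}

\begin{document}

\title[Goldbach's problem for smooth numbers]{Goldbach's problem for almost all smooth numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hardy--Littlewood formula for sums of two primes holds for almost all $y$-smooth integers up to $x$ whenever $y\to\infty$, however slowly. The mean error is $O_A((\log y)^{-A})$, uniformly for $2\le y\le x$. Known bounds for the exceptional set in Goldbach's problem reach only $y\ge(\log x)^{2+\epsilon}$, even on the generalized Riemann hypothesis.

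In particular, there is a finite set of primes such that infinitely many sums of two primes have all their prime factors in this set. The main ingredients are a large values estimate for exponential sums over very smooth numbers and a transference inequality for binary problems.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation: almost all integers}

This paper concerns the quantitative form of Goldbach's conjecture put forward by Hardy and Littlewood \cite{HaLi3}. Our aim is to prove it for almost all members of some extremely thin sets. Write
$$
R(n):=\sum_{p+p'=n}\log p\,\log p',
$$
where $p$ and $p'$ run over primes.

\begin{conj}[Hardy--Littlewood]
\label{conj:HL}
As $n\to\infty$ through even integers, $R(n)\sim \fS(n)\,n$, where
$$
\fS(n):=\prod_p\Big(1+\frac{c_p(n)}{(p-1)^2}\Big).
$$
\end{conj}

Here $c_q(n)$ is Ramanujan's sum, so $c_p(n)$ is $p-1$ if $p\mid n$ and $-1$ otherwise. The singular series $\fS(n)$ vanishes for odd $n$ and exceeds $1$ for even $n$. The conjecture has long been known on average (see \cite[Ch.~3]{Va}).

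\begin{thm}[Chudakov, van der Corput, Estermann]
\label{thm:classical}
For every $A>0$,
$$
\sum_{n\le x}\Big|\frac{R(n)}{n}-\fS(n)\Big|\ll_A \frac{x}{(\log x)^A}.
$$
\end{thm}

Much later work has gone into counting the even $n\le x$ that are not sums of two primes. Montgomery and Vaughan \cite{MoVa} saved a power of $x$, and Pintz \cite{Pi} obtained the exponent $0.72$. Using the zero-free half-plane for Dirichlet $L$-functions recently announced by OpenAI, Pintz and Alth\"ofer \cite{PiAl} reached $7/12+\epsilon$, and Li and Liu \cite{LiLi} a bound of square-root size. Square-root size is also what Hardy and Littlewood \cite{HaLi5} deduced from the generalized Riemann hypothesis.

\subsection{Background and motivation: thin sequences}

These bounds say nothing about a sequence with fewer than $x^{1/2}$ terms up to $x$, and it is a standard problem to show that almost all terms of such a sequence are nonetheless sums of two primes. For polynomial values this was done by Perelli \cite{Pe}, with sharper estimates in \cite{BrKaWo, AlChPePi}. Br\"udern and Perelli \cite{BrPe} treated the even integers nearest to $\exp((\log n)^\gamma)$ for $1<\gamma<3/2$. Their sequences have more than $\exp((\log x)^{2/3})$ terms up to $x$.

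Smooth numbers give a natural family of sets that goes well below this size. An integer is \emph{$y$-smooth} if none of its prime factors exceeds $y$, and $\Psi(x,y)$ denotes the number of $y$-smooth integers in $[1,x]$. For fixed $\kappa>1$ and for fixed $y$ respectively, one has \cite{HiTe2}
$$
\Psi(x,(\log x)^\kappa)=x^{1-1/\kappa+o(1)},\qquad \Psi(x,y)\asymp_y(\log x)^{\pi(y)}.
$$
Thus the results above imply that almost all even $y$-smooth numbers are sums of two primes when $y\ge(\log x)^{2+\epsilon}$. We know of no earlier result for smaller $y$. In particular, it seems to have been open whether the largest prime factor of $p+p'$ tends to infinity.

\subsection{Main results}

We show that Theorem \ref{thm:classical} holds for smooth numbers in the entire range of $x$ and $y$.

\begin{thm}
\label{thm:main}
For every $A>0$, uniformly for $2\le y\le x$,
$$
\sum_{\substack{n\le x\\ n\ y\text{-smooth}}}\Big|\frac{R(n)}{n}-\fS(n)\Big|\ll_A\frac{\Psi(x,y)}{(\log y)^A}.
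$$
\end{thm}

Theorem \ref{thm:classical} is the case $y=x$. The even $y$-smooth integers up to $x$ number $\Psi(x/2,y)\gg\Psi(x,y)$ (see \cite[Thm.~3]{HiTe1}). Hence all but a proportion $O_A((\log y)^{-A})$ of them are sums of two primes. This bound does not involve $x$, so the argument also has content for constant $y$.

\begin{thm}
\label{thm:fixed}
There is an absolute constant $y_0$ with the following property. For each fixed $y\ge y_0$ and all sufficiently large $x$, at least $99\%$ of the $y$-smooth integers in $(x/2,x]$ are sums of two primes. In particular, infinitely many sums of two primes have no prime factor exceeding $y_0$.
\end{thm}

At one point the proof of Theorem \ref{thm:main} uses the non-existence of Landau--Siegel zeros, from the recent preprint \cite{Op} (see also \cite{Gu}). We state it as Theorem \ref{thm:siegel}. The proof of Theorem \ref{thm:fixed} does not use it.

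Both theorems rest on the following estimate. As usual $e(\theta)=e^{2\pi i\theta}$.

\begin{thm}
\label{thm:large}
Let $B>0$, let $y$ be sufficiently large in terms of $B$, and let $x\ge y$. Let $\cS$ be the set of $y$-smooth integers in $(x/2,x]$, and for complex numbers $|\eta_s|\le1$ put
\begin{equation}
\label{Kdef}
K(\theta):=\frac1{\#\cS}\sum_{s\in\cS}\eta_s e(s\theta).
\end{equation}
Then
$$
\meas\{\theta\in[0,1]:\ |K(\theta)|\ge(\log y)^{-B}\}\le x^{-1+(\log y)^{-1/5}}.
$$
\end{thm}

When $y$ exceeds a large power of $\log x$, Harper's restriction theorem \cite{Ha2} gives stronger information. The point of Theorem \ref{thm:large} is that $y$ need not grow with $x$. Its proof uses Parseval's identity to locate $\theta$ one digit at a time, an idea found in the work of Host \cite{Ho} and of Bourgain, Lindenstrauss, Michel and Venkatesh \cite{BoLiMiVe} on the maps $\times a$ and $\times b$. We combine this with a martingale that reveals the prime factors of a random smooth number in decreasing order.

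Dividing the circle according to the size of a thin exponential sum goes back to Linnik's work on primes and powers of $2$; see \cite{Ga2, HBPu}. In that problem the thin sum occurs to a high power, and two of its factors are spent on a sieve bound that removes a loss of $\log x$. Here $K$ occurs only to the first power. We raise the power by a transference argument, at the cost of a power of $\log y$ only. This follows the method of Green and Tao \cite{GrTa} and the densification of Conlon, Fox and Zhao \cite{CoFoZh}, which Tao and Ziegler \cite{TaZi} applied to intervals of shifts of polylogarithmic length. The required averages of singular series over smooth shifts are handled by expansion in Ramanujan sums. On the major arcs we follow \cite{MoVa}.

\subsection{Fixed sets of primes}

We have not computed $y_0$, and our argument would give a very large value. For a fixed $y$ we also do not show that the proportion of exceptions tends to zero with $x$. Whether infinitely many powers of $2$ are sums of two primes remains open.

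\section{Some preliminary estimates}

We use the following notation throughout.

\begin{itemize}
\item Unless stated otherwise, $y$ is large and $x\ge y$. We put $L:=\log x$ and $\ell:=\log y$, so that $\ell\le L$.

\item A quantity is \emph{negligible}, written $O(\ell^{-\infty})$, if for every $B$ it is $O_B(\ell^{-B})$ uniformly for $x\ge y\ge y_1(B)$.

\item $\cS(z,v)$ is the set of $v$-smooth integers in $(z/2,z]$, and $N(z,v)$ is its cardinality. We put $\cS:=\cS(x,y)$ and $D:=N(x,y)$.

\item $\E$ and $\Prob$ refer to independent uniform random elements $s,s',\dots$ of $\cS$.

\item We put $w:=\min\big(y,\exp((\log L)^2)\big)$ and $W:=\prod_{p\le w}p$. Then $(\log \ell)^2\le\log w\le\ell$, so $w^{-1/2}$ is negligible.
\end{itemize}

\subsection{Counts of smooth numbers}

For $v\ge2$, taking odd parts is a bijection from $\cS(z,v)$ to the odd $v$-smooth integers in $[1,z]$. Hence $N(z,v)$ is nondecreasing in $z$, and $D\ge\Psi(x,y)/(2L)$. Counting the integers composed of the first $\lceil B\rceil$ primes gives
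\begin{equation}
\label{Psi_lower}
\Psi(z,y)\gg_B(\log z)^B\qquad(z\ge2,\ y\ge y_1(B)).
\end{equation}
It follows that $L^C/D$ is negligible for every fixed $C$.

\begin{lem}
\label{lem:counts}
Let $z\ge1$ and $v\ge3$.
\begin{enumerate}
\item[(a)] $\Psi(z,v)\ll\big(\log v+(\log z)/\pi(v)\big)N(z,v)$.
\item[(b)] For a prime $p\ge5$,
$$
N(z/p,p)\log p\le\frac{2\log z}{\pi(p-1)}\,N(z,p-1).
$$
\item[(c)] For $2\le u\le v$, the mean over $s\in\cS(z,v)$ of $\sum_{p\le u}\ord_p(s)\log p$ is at most $\pi(u)\big(\log v+2(\log z)/\pi(v)\big)$.
\item[(d)] If $z$ is large, $v\le\log z$ and $1\le H\le(\log z)^2$, then $N(Hz,v)\ll N(z,v)$.
\end{enumerate}
\end{lem}

\begin{proof}
For $s\in\cS(z,v)$ with odd part $m$, put $t(s):=\log(z/m)$. For every prime $p\le v$,
\begin{equation}
\label{valuation}
\sum_{s}\ord_p(s)=\sum_{k\ge1}N(z/p^k,v)=\sum_s\Big\lfloor\frac{t(s)}{\log p}\Big\rfloor,
\end{equation}
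where $s$ runs over $\cS(z,v)$. The second equality holds also for $p>v$. Multiply by $\log p$ and sum over $p\le v$. Since $\lfloor a\rfloor\ge a/2$ for $a\ge1$, we get
\begin{equation}
\label{chebyshev}
\sum_{s:\ t(s)\ge\log v}t(s)\le\frac{2\log z}{\pi(v)}\,N(z,v).
\end{equation}
Thus the mean of $t(s)$ is at most $\log v+2(\log z)/\pi(v)$. This gives (c) by \eqref{valuation}, and it gives (a) because $\Psi(z,v)=\sum_s(1+\lfloor t(s)/\log2\rfloor)$. For (b), apply \eqref{chebyshev} with $v=p-1$ to
$$
N(z/p,p)=\sum_{k\ge1}N(z/p^k,p-1)=\sum_{s\in\cS(z,p-1)}\Big\lfloor\frac{t(s)}{\log p}\Big\rfloor.
$$

For (d), put $r:=\pi(v)$, $F(u):=N(e^u,v)$ and $F_1(u):=\int_0^uF$. Thus $F_1(u)$ is the sum of $(u-\log m)_+$ over odd $v$-smooth $m$. By \eqref{valuation} with $z=e^u$,
$$
uF(u)=\sum_s\Big(t(s)+\sum_{3\le p\le v}\Big\lfloor\frac{t(s)}{\log p}\Big\rfloor\log p\Big),
$$
and therefore
$$
rF_1(u-\log v)\le uF(u)\le rF_1(u).
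$$
The second inequality shows that $u^{-r}F_1(u)$ is nonincreasing for $u>0$. Taking $u=\log z$ and $h=2\log u$, we obtain
$$
F(u+h)\le\frac ruF_1(u+h)\le\Big(\frac{u+h}{u-h}\Big)^r\,\frac ruF_1(u-h)\le\Big(\frac{u+h}{u-h}\Big)^rF(u).
$$
Since $rh\le2\pi(u)\log u\ll u$, this proves (d).
\end{proof}

We need two results on smooth numbers from the literature. Konyagin and Pomerance \cite[Thm.~2.1]{KoPo} proved that
\begin{equation}
\label{KP}
\Psi(x,y)\ge x^{1-(\log L)/\ell}\qquad(x\ge4,\ 2\le y\le x).
\end{equation}
Harper's equidistribution theorem \cite[Thm.~1]{Ha1} implies that there is an absolute constant $C_1$ such that, for $v\ge C_1$, $2\le q\le v^2$, $z\ge\max(v,q^{C_1})$ and $(b,q)=1$,
\begin{equation}
\label{Harper}
\#\{n\le z:\ n\text{ is $v$-smooth},\ n\equiv b\ (\mathrm{mod}\ q)\}\le\frac{2\Psi(z,v)}{\phi(q)}.
\end{equation}

Let $\kappa(z,v;p)$ denote the largest proportion of $\cS(z,v)$ that lies in a single residue class modulo $p$.

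\begin{lem}
\label{lem:classes}
Let $v$ be sufficiently large and let $p>v$ be prime.
\begin{enumerate}
\item[(a)] If $v\le\log z$ and $2\le H\le\min(p-1,(\log z)^2)$, then
$$\kappa(z,v;p)\ll\frac{\log H}{\Psi(H,v)}.$$
\item[(b)] If $v>\log z\ge(\log p)^2$ and $p\le v^2$, then $\kappa(z,v;p)\ll(\log p)/p$.
\end{enumerate}
\end{lem}

\begin{proof}
Only classes $b\not\equiv0\pmod p$ are occupied. For (a), consider the products $cs$, where $c\le H$ is $v$-smooth and $s\in\cS(z,v)$ lies in the class $b$. They are distinct, since the class of $cs$ determines $c$. They are also $v$-smooth and lie in $(z/2,Hz]$. So there are $\ll N(Hz,v)\log H$ of them, and (a) follows from Lemma \ref{lem:counts}(d). Part (b) follows from \eqref{Harper} and Lemma \ref{lem:counts}(a).
\end{proof}

Taking $H=p-1$ in (a) and using \eqref{Psi_lower}, we obtain two consequences:
\begin{align}
\label{kappa1}
\kappa(z,p-1;p)&\ll(\log p)/p &&(p\text{ large},\ \log z\ge(\log p)^2),\\
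\label{kappa2}
\kappa(x,y;p)&\ll_B(\log p)^{-B} &&(y_1(B)\le y<p\le L^2).
\end{align}

The next lemma says that primes beyond $w$ have almost no effect on a singular series averaged over $\cS$. Put
$$
\Pi_C(h):=\prod_{p\mid h,\ p>w}\Big(1+\frac Cp\Big)\quad(h\ne0),\qquad\Pi_C(0):=1.
$$

\begin{lem}
\label{lem:tail}
For fixed $C\ge0$, uniformly for integers $|b|\le10x$,
$$
\E\,\Pi_C(s-b)=1+O(\ell^{-\infty}).
$$
\end{lem}

\begin{proof}
A nonzero $h=s-b$ has $O(L)$ prime factors. Those exceeding $\max(w,L^2)$ therefore contribute a factor $1+O(w^{-1/2})$. This settles the case $w\ge L^2$. Otherwise $w=y<L^2$, and
$$
\prod_{\substack{p\mid h\\ y<p\le L^2}}\Big(1+\frac Cp\Big)-1
\le\sum_{\substack{p\mid h\\ y<p\le L^2}}\frac Cp\prod_{p'<p}\Big(1+\frac C{p'}\Big)
\ll\sum_{\substack{p\mid h\\ y<p\le L^2}}\frac{(\log p)^C}{p}.
$$
By \eqref{kappa2} with $B+C$ in place of $B$, the expectation of the right side is $\ll\sum_{p>y}p^{-1}(\log p)^{-B}\ll\ell^{-B}$.
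\end{proof}

\subsection{Ramanujan sums and a sieve majorant}

Let $M(F)$ denote the mean value of a periodic function $F$ on $\mathbb{Z}$. Recall that $c_q(n)=\sum_{d\mid(q,n)}d\mu(q/d)$ is multiplicative in $q$, that $|c_q(n)|\le\phi(q)$, and that $M(c_qc_{q'})=\phi(q)\one_{q=q'}$. Our model for the primes is
\begin{equation}
\label{model}
\Lambda_w(n):=\frac W{\phi(W)}\one_{(n,W)=1}=\sum_{q\mid W}\frac{\mu(q)}{\phi(q)}c_q(n).
\end{equation}
It satisfies $0\le\Lambda_w\ll\ell$. For the primes beyond $w$ we use Selberg's weights, written in terms of Ramanujan sums (compare \cite{RaRu}). With $Z:=x^{1/100}$, put
$$
\lambda(n):=\sum_{\substack{q\le Z\\(q,W)=1}}\frac{\mu(q)}{\phi(q)}c_q(n),\qquad
G:=\sum_{\substack{q\le Z\\(q,W)=1}}\frac{\mu(q)^2}{\phi(q)},
$$
and define the even functions
$$
\rho:=\frac12\Big(1+\frac{\lambda^2}G\Big),\qquad\nu:=\Lambda_w\,\rho.
$$
By orthogonality $M(\rho)=1$. For a prime $p>\sqrt x$ we have $\lambda(p)=G$. Also $GW/\phi(W)\ge\sum_{q\le Z}\mu(q)^2/\phi(q)\ge\log Z$. Hence
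\begin{equation}
\label{majorant}
\nu(p)\ge L/200\quad(p>\sqrt x),\qquad\nu\ge\Lambda_w/2.
\end{equation}

\begin{lem}
\label{lem:correlations}
Let $k\le8$, let $\mathbf h=(h_1,\dots,h_k)\in\mathbb{Z}^k$ and $J\subseteq\{1,\dots,k\}$, and put
$$
\fS_w(\mathbf h):=M\Big(\prod_{i\le k}\Lambda_w(\,\cdot+h_i)\Big)\ll\ell^8,\qquad
M_J:=M\Big(\prod_{j\in J}\rho(\,\cdot+h_j)\Big).
$$
For any interval $I$ of length $|I|\le4x$,
\begin{equation}
\label{correlation}
\sum_{n\in I}\prod_{i\le k}\Lambda_w(n+h_i)\prod_{j\in J}\rho(n+h_j)
=|I|\,\fS_w(\mathbf h)M_J\big(1+O(e^{-\sqrt L})\big)+O(\sqrt x).
\end{equation}
Moreover, there is an absolute constant $C$ such that $M_J\ll L^C$ and, if the $h_i$ are distinct,
\begin{equation}
\label{MJ}
M_J-1\ll\frac1w+\sum_{i<j}\big(\Pi_C(h_i-h_j)-1\big).
\end{equation}
\end{lem}

\begin{proof}
The function $\lambda$ is a linear combination of the functions $\one_{d\mid n}$ with $(d,W)=1$. The absolute values of the coefficients sum to at most $\sum_{q\le Z}\sigma(q)/\phi(q)\ll Z$. So the nonnegative sequence $a_n=\prod_{j\in J}\rho(n+h_j)$ satisfies
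$$
\sum_{\substack{n\in I\\ n\equiv b\ (\mathrm{mod}\ d)}}a_n=\frac{|I|M_J}{d}+O(Z^{16})
$$
for all $b$ and all $d\mid W$. We sift out the classes $-h_i$ modulo each $p\le w$. If they cover every class for some $p$, then the left side of \eqref{correlation} and $\fS_w(\mathbf h)$ both vanish. Otherwise we apply the fundamental lemma of the sieve \cite[Lem.~6.3]{IwKo} in dimension $8$ with level $x^{1/10}$. The relative error is $O(\exp(-L/(10\log w)))=O(e^{-\sqrt L})$. The remainder terms contribute $\ll\ell^8Z^{16}\sum_{d\le x^{1/10}}8^{\omega(d)}\ll\sqrt x$, where $\omega(d)$ counts the prime divisors of $d$. This proves \eqref{correlation}.

Next let $d$ be squarefree and coprime to $W$. On a class $n\equiv b\pmod d$,
$$
\lambda(n)=\sum_{r\mid d}\frac{\mu(r)c_r(b)}{\phi(r)}\sum_{\substack{q\le Z/r\\(q,dW)=1}}\frac{\mu(q)}{\phi(q)}c_q(n).
$$
Each inner sum has period coprime to $d$, so its mean square on the class is at most $G$. By the triangle inequality,
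\begin{equation}
\label{conditional}
\text{the mean of $\rho$ on any class modulo $d$ is at most }4^{\omega(d)}.
\end{equation}

The value $\rho(n)$ depends only on which primes $p\in(w,Z]$ divide $n$. For such $p$, let $\alpha_p$ be the law of the vector $(\one_{p\mid n+h_j})_{j\in J}$ when $n$ is uniform modulo $p$. Let $\alpha_p^0$ be the law with the same marginals and independent coordinates. The total variation norm $\|\alpha_p-\alpha_p^0\|$ is always $O(1/p)$, and it is $O(1/p^2)$ if the $h_i$ are distinct modulo $p$. By the Chinese remainder theorem, $M_J$ is the integral of a product of $|J|$ copies of $\rho$ against
$$
\bigotimes_p\alpha_p=\sum_{\mathcal T}\ \bigotimes_{p\in\mathcal T}(\alpha_p-\alpha_p^0)\otimes\bigotimes_{p\notin\mathcal T}\alpha_p^0,
$$
where $\mathcal T$ runs over sets of primes in $(w,Z]$. The empty set contributes $M(\rho)^{|J|}=1$. For any other $\mathcal T$, fix the coordinates at the primes in $\mathcal T$. The remaining integral splits into $|J|$ factors, each at most $4^{|\mathcal T|}$ by \eqref{conditional}. Hence
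$$
|M_J-1|\le\prod_{w<p\le Z}\big(1+4^8\|\alpha_p-\alpha_p^0\|\big)-1.
$$
This gives $M_J\ll L^C$. For distinct $h_i$ it gives $M_J-1\ll w^{-1}+\Pi_{C_0}(\Delta)-1$, where $\Delta=\prod_{i<j}(h_i-h_j)$ and $C_0$ is absolute. There are at most $28$ factors in $\Delta$, so $\Pi_{C_0}(\Delta)\le\max_{i<j}\Pi_C(h_i-h_j)$ for $k\ge2$ and $C=(1+C_0)^{28}$. This proves \eqref{MJ}.
\end{proof}

In particular, the sum of $\nu$ over any interval of length at most $4x$ is $O(x)$.

\subsection{Primes and Dirichlet characters}

We use Gallagher's prime number theorem \cite{Ga1} in the form given in \cite[Lems.~4.1 and 4.3]{MoVa}.

\begin{thm}[Gallagher]
\label{thm:gallagher}
There are absolute constants $c_1,c_2,c_3>0$ such that the following holds for $e^{\sqrt L}\le Q\le x^{c_1}$. At most one primitive character $\tilde\chi$ of conductor $\tilde r\le Q$ has a real zero $\tilde\beta\ge1-c_2/\log Q$ of its $L$-function. If it exists, then $\tilde\chi$ is quadratic and $1-\tilde\beta\gg\tilde r^{-1/2}(\log\tilde r)^{-2}$. Moreover,
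$$
\sum_{r\le Q}\ \sum_{\substack{\chi\ (\mathrm{mod}\ r)\\ \mathrm{primitive}}}\max_{I}\ \frac1{|I|+x/Q}\,\Big|\sideset{}{^\#}\sum_{p\in I}\chi(p)\log p\Big|\ll\exp\Big(-\frac{c_3L}{\log Q}\Big),
$$
where $I$ runs over subintervals of $[1,x]$. The symbol $\#$ means that $\sum_{n\in I}1$ is subtracted when $r=1$, and that $\sum_{n\in I}n^{\tilde\beta-1}$ is added when $\chi=\tilde\chi$.
\end{thm}

The following is the main theorem of \cite{Op}.

\begin{thm}[OpenAI]
\label{thm:siegel}
There is an absolute constant $c>0$ such that $1-\beta\ge c/\log r$ whenever $\chi$ is a primitive real character of conductor $r\ge3$ and $\beta\in(0,1)$ is a zero of its $L$-function.
\end{thm}

\section{Large values of exponential sums: a proof of Theorem \ref{thm:large}}

\begin{proof}[Proof of Theorem \ref{thm:large}]
Put $\epsilon:=\ell^{-B}$ and $E:=\{\theta\in[0,1]:|K(\theta)|\ge\epsilon\}$. If $\ell>(\log L)^4$, then Parseval's identity and \eqref{KP} give
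$$
\meas E\le\frac1{\epsilon^2D}\le2L^{2B+1}x^{-1+\ell^{-3/4}}.
$$
This suffices, since $2L^{2B+1}\le e^{\sqrt L}\le x^{\ell^{-1/2}}$.

We may therefore assume that $\ell\le(\log L)^4$. Put $u:=\min(y,L)^{1/2}$. Then $\log u\ge\frac12\ell^{1/4}$, so both $1/\pi(u)$ and $L^{-1/2}$ are negligible. The rest of the proof has three steps.

\medskip
\emph{Step 1:} We attach to each $s\in\cS$ a sequence of exponential sums. Let $d_p(s)$ be the largest divisor of $s$ composed of primes greater than $p$. A \emph{node} is a triple $(p,d,a)$, where $p\in(u,y]$ is prime, $d$ is composed of primes in $(p,y]$, $a\ge0$ is an integer, and $z:=x/(dp^a)\ge1$. Let $K_{p,d,a}(\theta)$ be the mean of $\eta_se(s\theta)$ over the nonempty set
$$
\cS_{p,d,a}:=\{s\in\cS:\ d_p(s)=d,\ \ord_p(s)=a\}=dp^a\cdot\cS(z,p-1).
$$
This function has period $1/(dp^a)$. Call the node \emph{long} if $\log z\ge\sqrt L$. In that case $\log z\ge\ell^2\ge(\log p)^2$, so orthogonality and \eqref{kappa1} give, for every $\theta$,
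\begin{equation}
\label{onedigit}
\frac1p\sum_{b=0}^{p-1}\Big|K_{p,d,a}\Big(\theta+\frac b{dp^{a+1}}\Big)\Big|^2\le\kappa(z,p-1;p)\le\frac{C_2\ell}p,
\end{equation}
with $C_2$ absolute.

The \emph{path} of $s$ consists of the nodes $(p,d_p(s),a)$ with $p>u$ and $0\le a<\ord_p(s)$, ordered by decreasing $p$ and then by increasing $a$. Let $p_1\ge\dots\ge p_k$ be the prime factors of $s$ exceeding $u$, listed with multiplicity, so that $k\le L/\log u$. The $j$th node of the path has $p=p_j$ and $dp^a=p_1\cdots p_{j-1}$. Write $K_j$ for its exponential sum.

We say that $s$ \emph{captures} $\theta$ if there is a set $J$ of indices of long nodes on its path such that
$$
|K_j(\theta)|\ge\epsilon/4\quad\text{for all }j\in J,\qquad\prod_{j\in J}p_j\ge x^{1-1/\ell}.
$$

\medskip
\emph{Step 2:} We show that each $s$ captures only a small set. For any set $J$ of indices of long nodes on its path,
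$$
\int_0^1\prod_{j\in J}|K_j(\theta)|^2\,d\theta\le\prod_{j\in J}\frac{C_2\ell}{p_j}.
$$
Indeed, let $j$ be the least element of $J$. All the other factors have period $1/(p_1\cdots p_j)$. Averaging over the translations by $b/(p_1\cdots p_j)$ with $0\le b<p_j$, we remove the factor $|K_j|^2$ by \eqref{onedigit}, and then we use induction.

Now apply Markov's inequality and sum over the sets $J$ with $\prod_{j\in J}p_j\ge x^{1-1/\ell}$. The set of $\theta\in[0,1]$ captured by $s$ has measure at most
\begin{equation}
\label{captured}
x^{-1+1/\ell}\big(1+16C_2\ell\epsilon^{-2}\big)^{L/\log u}=x^{-1+O_B(\ell^{-1/4}\log\ell)}.
\end{equation}

\medskip
\emph{Step 3:} We show that each $\theta\in E$ is captured with probability at least $\epsilon/4$. Choose $\zeta$ with $|\zeta|=1$ and $\zeta K(\theta)\ge\epsilon$, and put $X:=\Re(\zeta\eta_se(s\theta))$. Then $|X|\le1$ and $\E X\ge\epsilon$. Reveal the exponents $\ord_p(s)$ for $p\in(u,y]$, in decreasing order of $p$. The conditional expectations of $X$ form a martingale. Just before $\ord_p(s)$ is revealed its value is $X_p(d_p(s))$, where
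$$
X_p(d):=\E\big(X\mid d_p(s)=d\big).
$$
If $d_p(s)=d$ and $\ord_p(s)=a$, then its next value is $\Re(\zeta K_{p,d,a}(\theta))$.

Stopping the martingale when it first falls below $\epsilon/2$, we see that
\begin{equation}
\label{stays}
\Prob\big(X_p(d_p(s))\ge\epsilon/2\ \text{ for all }p\in(u,y]\big)\ge\epsilon/2.
\end{equation}
Call a node \emph{bad} if $|\Re(\zeta K_{p,d,a}(\theta))-X_p(d)|>\epsilon/4$. The increments of the martingale are orthogonal, so their mean squares sum to at most $1$. Therefore
\begin{equation}
\label{fewbad}
\sum_{(p,d,a)\ \mathrm{bad}}\Prob(s\in\cS_{p,d,a})\le16\epsilon^{-2}.
\end{equation}
The path of $s$ contains $(p,d,a)$ exactly when $s\in dp^{a+1}\cdot\cS(z/p,p)$. By Lemma \ref{lem:counts}(b),
$$
\Prob\big((p,d,a)\text{ is on the path of }s\big)\log p\le\frac{2L}{\pi(u)}\,\Prob(s\in\cS_{p,d,a}).
$$
With \eqref{fewbad}, this shows that the sum of $\log p_j$ over the bad nodes on the path has expectation at most $32L/(\epsilon^2\pi(u))$.

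Let $J(s)$ index the nodes on the path that are long and not bad, and put
$$
\Delta(s):=L-\sum_{j\in J(s)}\log p_j\ge0.
$$
Besides the bad nodes, there are three contributions to $\Delta(s)$. First, $L-\log s\le\log2$. Second, if the $j$th node is the first that is not long, then $p_j\cdots p_k\le x/(p_1\cdots p_{j-1})<e^{\sqrt L}$. Third, the prime factors up to $u$ are covered by Lemma \ref{lem:counts}(c). Altogether,
$$
\E\,\Delta(s)\le\frac{32L}{\epsilon^2\pi(u)}+\log2+\sqrt L+\ell\sqrt L+\frac{2L\sqrt y}{\pi(y)}\le\frac{\epsilon L}{4\ell}
$$
once $y$ is large in terms of $B$. Hence $\Prob(\Delta(s)>L/\ell)\le\epsilon/4$. So with probability at least $\epsilon/4$, the event in \eqref{stays} occurs and $\Delta(s)\le L/\ell$. In that case $s$ captures $\theta$, with $J=J(s)$.

By Fubini's theorem, $\meas E$ is at most $4/\epsilon$ times the quantity \eqref{captured}. This is at most $x^{-1+\ell^{-1/5}}$ for large $y$.
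\end{proof}

\section{Averages over smooth shifts: a transference inequality}

The weight $\nu$ is of size at least $L/200$ on the primes in $(\sqrt x,x]$. We show that, against the square of an average over smooth shifts, it behaves like a weight of size $O(\ell)$.

\begin{prop}
\label{prop:transference}
Let $\eta_s\in[-1,1]$ for $s\in\cS$. Let $g:\mathbb{Z}\to\mathbb{R}$ be supported in $[1,x]$ and satisfy $|g|\ll\nu$. Put
$$
T_1g(n):=\E\,\eta_s\,g(n+s),\qquad T_2g(n):=\E\,\eta_s\eta_{s'}\,g(n+s-s').
$$
Then for $T=T_1$ and for $T=T_2$,
$$
\sum_n\nu(n)\,Tg(n)^2\ll\ell\sum_nTg(n)^2+O(x\ell^{-\infty}).
$$
\end{prop}

\begin{proof}
Write $Tg(n)=\E\,\xi g(n+t)$, where the random pair $(t,\xi)$ is $(s,\eta_s)$ or $(s-s',\eta_s\eta_{s'})$. Let $(t_i,\xi_i)$ for $1\le i\le4$ be independent copies, and let $\E_i$ denote the average over the $i$th copy. Put $U:=\nu-\Lambda_w=\Lambda_w(\rho-1)$. Since $\Lambda_w\ll\ell$, it is enough to show that
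$$
\Sigma:=\sum_nU(n)\,Tg(n)^2=\E\sum_nU(n)\,\xi_1\xi_3\,g(n+t_1)g(n+t_3)
$$
is $O(x\ell^{-\infty})$.

Substitute $m=n+t_1+t_3$. With $I=[-2x,2x]$, this gives
$$
\Sigma=\sum_{m\in I}\E_1\,\xi_1g(m-t_1)\ \E_3\,\xi_3g(m-t_3)\,U(m-t_1-t_3).
$$
Apply the Cauchy--Schwarz inequality with the weight $\nu(m-t_1)$, whose sum over $I$ is $O(x)$, and expand the square:
$$
\Sigma^2\ll x\sum_{m\in I}\E_3\E_4\,\nu(m-t_3)\nu(m-t_4)\,\Big|\E_1\,\nu(m-t_1)\prod_{j=3,4}U(m-t_1-t_j)\Big|.
$$
A second application gives $\Sigma^4\ll x^2\,\Sigma'\,\Sigma''$, where
\begin{align*}
\Sigma'&:=\E\sum_{m\in I}\nu(m-t_3)\nu(m-t_4),\\
\Sigma''&:=\E\sum_{m\in I}\ \prod_{i=1}^4\nu(m-t_i)\prod_{i=1,2}\ \prod_{j=3,4}U(m-t_i-t_j).
\end{align*}

Let $\mathbf h$ be the vector of the eight shifts $-t_i$ and $-t_i-t_j$ that occur in $\Sigma''$. The difference of any two of them is a nonzero linear form, with coefficients in $\{0,\pm1\}$, in at most eight independent elements of $\cS$. Fix all of these elements except one that has a nonzero coefficient. The difference then has the form $\pm(s-b)$ with $|b|\le7x$. So it vanishes with probability at most $1/D$, and Lemma \ref{lem:tail} applies to it. By Lemma \ref{lem:correlations}, $\E|M_J-1|$ is therefore negligible for every $J\subseteq\{1,\dots,8\}$, and
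$$
\E\sum_{m\in I}\ \prod_{i\le8}\Lambda_w(m+h_i)\prod_{j\in J}\rho(m+h_j)=4x\,\E\,\fS_w(\mathbf h)+O(x\ell^{-\infty}).
$$
The main term does not depend on $J$. It therefore cancels when we expand the four factors $\rho-1$ in $\Sigma''$, leaving $\Sigma''=O(x\ell^{-\infty})$. The same argument with two shifts gives $\Sigma'\ll x\ell^8$. Hence $\Sigma=O(x\ell^{-\infty})$.
\end{proof}

\section{Sums of two primes: a proof of Theorems \ref{thm:main} and \ref{thm:fixed}}

Both theorems follow from an estimate on a dyadic interval.

\begin{prop}
\label{prop:dyadic}
We have $\E\,|R(s)-s\,\fS(s)|=O(x\ell^{-\infty})$. In the range $y\le\log\log x$ the proof does not use Theorem \ref{thm:siegel}.
\end{prop}

\begin{proof}
The proof has five steps. For a finitely supported function $F$ we write $\widehat F(\theta)=\sum_nF(n)e(n\theta)$.

\medskip
\emph{Step 1:} We reduce to an integral over a small set. Let $\vartheta(n):=\log n$ if $n$ is a prime in $(\sqrt x,x]$, and $\vartheta(n):=0$ otherwise. Put
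$$
\vartheta_0:=\Lambda_w\one_{[1,x]},\qquad f:=\vartheta+\vartheta_0,\qquad g:=\vartheta-\vartheta_0.
$$
By \eqref{majorant}, $|f|,|g|\ll\nu$. For $s\in\cS$ we have $\vartheta*\vartheta(s)=R(s)+O(\sqrt xL^2)$. Lemma \ref{lem:correlations} with $\mathbf h=(0,-s)$ and $J=\emptyset$ gives
$$
\vartheta_0*\vartheta_0(s)=s\prod_{p\le w}\Big(1+\frac{c_p(s)}{(p-1)^2}\Big)+O(x\ell^{-\infty}).
$$
This product is $O(\ell)$, and the corresponding product over $p>w$ lies between $1-O(1/w)$ and $\Pi_2(s)$. Since $f*g=\vartheta*\vartheta-\vartheta_0*\vartheta_0$, Lemma \ref{lem:tail} shows that it suffices to prove
\begin{equation}
\label{goal}
\E\,|f*g(s)|=O(x\ell^{-\infty}).
\end{equation}

Let $\eta_s$ be the sign of $f*g(s)$. Define $K$ by \eqref{Kdef}, and $T_1,T_2$ as in Proposition \ref{prop:transference}. For $j=1,2$ put
$$
I_j:=\frac1x\sum_nT_jg(n)^2=\frac1x\int_0^1|\widehat g|^2|K|^{2j}.
$$
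We have
$$
\E\,|f*g(s)|=\sum_nf(-n)\,T_1g(n),\qquad xI_1=\sum_ng(n)\,T_2g(n).
$$
Apply the Cauchy--Schwarz inequality with the even weight $\nu$ to each sum. By Proposition \ref{prop:transference},
\begin{equation}
\label{amplify}
\big(x^{-1}\E\,|f*g(s)|\big)^2\ll\ell I_1+O(\ell^{-\infty}),\qquad I_1^2\ll\ell I_2+O(\ell^{-\infty}).
\end{equation}

Put $\delta:=\ell^{-1/5}$. In the remaining steps we prove that
\begin{equation}
\label{smallset}
\int_E|\widehat g\,K|^2=O(x\ell^{-\infty})\qquad\text{whenever }E\subseteq[0,1],\ \meas E\le x^{-1+\delta}.
\end{equation}
Granting this, fix $B$ and take $E=\{|K|\ge\ell^{-B}\}$, as Theorem \ref{thm:large} allows. Since $|K|\le1$, we get $I_2\le\ell^{-2B}I_1+O(\ell^{-\infty})$. The second inequality in \eqref{amplify} now gives $I_1\ll_B\ell^{1-2B}$. As $B$ is arbitrary, the first inequality gives \eqref{goal}.

\medskip
\emph{Step 2:} We approximate $\widehat\vartheta_0$. Call a function on $\mathbb{R}/\mathbb{Z}$ \emph{small} if its $L^2$ norm is $O(\sqrt x\,\ell^{-\infty})$. Put
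$$
Q:=x^{2\delta}\ge\exp(2L^{4/5}),\qquad Y:=e^{\sqrt L}.
$$
Let $\fM$ be the union of the disjoint arcs $\{a/q+\beta:|\beta|\le Q/x\}$, where $1\le a\le q\le Q$ and $(a,q)=1$. Put $V(\beta):=\sum_{1\le n\le x}e(n\beta)$. Let $V_0$ be the function equal to $\mu(q)V(\beta)/\phi(q)$ on the arcs with $q\mid W$ and $q\le Y$, and to zero elsewhere. Define $V_1$ in the same way using the remaining arcs of $\fM$.

We claim that $\widehat\vartheta_0-V_0$ is small. Split the Ramanujan expansion \eqref{model} at $q=Y$. With $\gamma:=1/\log w$, Rankin's trick gives
$$
\Big|\sum_{q\mid W,\ q>Y}\frac{\mu(q)}{\phi(q)}c_q(n)\Big|\le Y^{-\gamma}\prod_{p\le w}\Big(1+\frac{3|c_p(n)|}{p-1}\Big)\ll Y^{-\gamma}\ell^3\,4^{\omega(n)}.
$$
The square of this, summed over $1\le n\le x$, is $\ll xL^{21}Y^{-2\gamma}$. Since $Y^{-\gamma}\le\exp(-\sqrt L/(\log L)^2)$, the terms with $q>Y$ contribute a small function to $\widehat\vartheta_0$. The other terms contribute
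$$
\sum_{q\mid W,\ q\le Y}\frac{\mu(q)}{\phi(q)}\sum_{\substack{1\le a\le q\\(a,q)=1}}V(\theta-a/q).
$$
Off its own arc, $V(\theta-a/q)$ has $L^2$ norm $\ll(x/Q)^{1/2}$. So this sum differs from $V_0$ by $O(Y(x/Q)^{1/2})$ in $L^2$, which proves the claim.

\medskip
\emph{Step 3:} We show that $V_1K$ is small. Put $h:=s-s'$. By orthogonality, for all $q$ and $\beta$,
\begin{equation}
\label{Kfarey}
\sum_{a=1}^q|K(a/q+\beta)|^2\le q\,\Prob(q\mid h).
\end{equation}
Hence
$$
\int_0^1|V_1K|^2\le x\,\E\sum_{\substack{q\le Q,\ q\mid h\\ q\nmid W\ \mathrm{or}\ q>Y}}\frac{\mu(q)^2q}{\phi(q)^2}.
$$
Note that $p/(p-1)^2\le4/p$. The event $h=0$ contributes $\ll xL^4/D$. The terms with $q\mid W$ and $q>Y$ contribute $\ll xY^{-\gamma}\ell^{12}$, again by Rankin's trick. For $h\ne0$, the terms with $q\nmid W$ sum to $\ll\ell^4(\Pi_4(h)-1)$, whose expectation is negligible by Lemma \ref{lem:tail}.

\medskip
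\emph{Step 4:} We show that $(\widehat\vartheta\,\one_{\fM}-V_0-V_1)K$ is small. For a primitive character $\chi$ of conductor $r\le Q$, put
$$
S_\chi(\beta):=\sum_n\vartheta(n)\chi(n)e(n\beta)-\one_{r=1}V(\beta).
$$
For a function $S$ on $[-Q/x,Q/x]$, let $\|S\|$ be its $L^2$ norm on that interval. Define a function supported on $\fM$ by
$$
F_\chi[S](a/q+\beta):=\one_{r\mid q}\,\frac{\chi(a)\tau(\overline\chi_q)}{\phi(q)}\,S(\beta),
$$
where $\chi_q$ is the character modulo $q$ induced by $\chi$ and $\tau$ is the Gauss sum. The support of $\vartheta$ is coprime to every $q\le Q$, so the usual expansion in characters reads
$$
\widehat\vartheta\,\one_{\fM}-V_0-V_1=\sum_\chi F_\chi[S_\chi].
$$

Since $|\tau(\overline\chi_q)|\le\sqrt r$, the bound \eqref{Kfarey} gives
$$
\int_0^1|F_\chi[S]\,K|^2\le\|S\|^2\ \E\sum_{\substack{q\le Q\\ r\mid q,\ q\mid h}}\frac rq\Big(\frac q{\phi(q)}\Big)^2.
$$
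For $h=0$ the inner sum is $O(L^2)$. For $h\ne0$ it is at most
$$
\one_{r\mid h}\Big(\frac{|h|}{\phi(|h|)}\Big)^3\ll\ell^3\big(\one_{r\mid h}+\Pi_{14}(h)-1\big).
$$
By Lemma \ref{lem:tail}, uniformly in $\chi$,
\begin{equation}
\label{Fchi}
\int_0^1|F_\chi[S]\,K|^2\ll\|S\|^2\big(\ell^3\,\Prob(r\mid h)+O(\ell^{-\infty})\big).
\end{equation}

Put $S_\chi^\#:=S_\chi$, except that if the character $\tilde\chi$ of Theorem \ref{thm:gallagher} exists, we put
$$
S_{\tilde\chi}^\#:=S_{\tilde\chi}+\widetilde V,\qquad\widetilde V(\beta):=\sum_{1\le n\le x}n^{\tilde\beta-1}e(n\beta).
$$
Gallagher's lemma \cite[Lem.~1]{Ga1} gives, for any coefficients $a_n$,
$$
\Big\|\sum_{1\le n\le x}a_ne(n\beta)\Big\|\ll\sqrt x\ \max_{\substack{I\subseteq[1,x]\\|I|\le x/Q}}\frac Qx\Big|\sum_{n\in I}a_n\Big|.
$$
Restoring the primes up to $\sqrt x$ changes each $\|S_\chi^\#\|$ by $O(\sqrt Q)$. So by Theorem \ref{thm:gallagher},
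$$
\sum_\chi\|S_\chi^\#\|\ll\sqrt x\exp(-c_3\ell^{1/5}/2)+Q^{5/2}.
$$
By \eqref{Fchi} and the triangle inequality, $\sum_\chi F_\chi[S_\chi^\#]K$ is small.

It remains to treat $F_{\tilde\chi}[\widetilde V]K$. We have $\|\widetilde V\|^2\ll x^{2\tilde\beta-1}$, so by \eqref{Fchi} it is enough that one of the quantities
$$
x^{\tilde\beta-1},\qquad\Prob(\tilde r\mid h)
$$
be negligible. Theorem \ref{thm:siegel} gives $x^{\tilde\beta-1}\le\exp(-c\ell^{1/5}/2)$, as required.

When $y\le\log L$ we can avoid Theorem \ref{thm:siegel}. If $\tilde r\le L^{3/2}$, then $1-\tilde\beta\gg L^{-4/5}$ by Theorem \ref{thm:gallagher}, so $x^{\tilde\beta-1}$ is negligible. Suppose that $\tilde r>L^{3/2}$. A $y$-smooth conductor of a quadratic character is at most $4\prod_{p\le y}p\le4^{y+1}<L^{3/2}$, so $\tilde r$ has a prime factor $p>y$. Lemma \ref{lem:classes}(a) with $H=\lfloor y\rfloor$ then gives $\Prob(\tilde r\mid h)\le\kappa(x,y;p)\ll\ell/y$, which is negligible.

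\medskip
\emph{Step 5:} By Steps 2--4, $\widehat gK$ differs by a small function from $\widehat\vartheta K(1-\one_{\fM})$. If $\theta\notin\fM$, Dirichlet's theorem provides a reduced fraction $a/q$ with $Q<q\le x/Q$ and $|\theta-a/q|\le q^{-2}$. Vinogradov's estimate \cite[Thm.~3.1]{Va} then gives
$$
\widehat\vartheta(\theta)\ll\big(xq^{-1/2}+x^{4/5}+(xq)^{1/2}\big)L^4\ll xQ^{-1/2}L^4.
$$
Hence, if $\meas E\le x^{-1+\delta}$,
$$
\int_{E\setminus\fM}|\widehat\vartheta K|^2\ll x^{1-\delta}L^8\le xL^8\exp(-L^{4/5}).
$$
This proves \eqref{smallset}, and with it the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For all $2\le y\le x$ we have
\begin{equation}
\label{dyadicsum}
\sum_{n\in\cS(x,y)}\Big|\frac{R(n)}n-\fS(n)\Big|\ll_A\frac{N(x,y)}{(\log y)^A}.
\end{equation}
When $y$ is large in terms of $A$, this is Proposition \ref{prop:dyadic}. For bounded $y$ it follows from the upper bound sieve, which gives $R(n)/n+\fS(n)\ll n/\phi(n)\ll\log y$ for $y$-smooth $n$.

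Now sum over the intervals $(x_j/2,x_j]$, where $x_j=2^{-j}x$. By \eqref{dyadicsum}, those with $x_j\ge y$ contribute $\ll_A\Psi(x,y)(\log y)^{-A}$. For $2\le x_j<y$ we have $\cS(x_j,y)=\cS(x_j,x_j)$, so these intervals contribute
$$
\ll_A\sum_{2\le x_j<y}\frac{x_j}{(\log x_j)^A}\ll_A\frac y{(\log y)^A}\ll\frac{\Psi(x,y)}{(\log y)^A}.
$$
The only remaining term is $n=1$, and it vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
Fix a large $y$, and let $x$ be so large that $y\le\log\log x$. If $s\in\cS$ is even and is not a sum of two primes, then $|R(s)-s\,\fS(s)|\ge x/2$. By Proposition \ref{prop:dyadic}, such $s$ make up a proportion $O(1/\log y)$ of $\cS$. This is less than $1/200$ when $y\ge y_0$.

The odd elements of $\cS$ number $N(x,y)-N(x/2,y)$. Counting lattice points in a simplex gives $N(x,y)\sim c_y(\log x)^{\pi(y)-1}$ with $c_y>0$, so their proportion tends to zero as $x\to\infty$. The theorem follows.
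\end{proof}

\end{document}
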